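\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{The Asymptotic Number of Finite Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an asymptotic formula, uniform in the prime $p$, for the number of isomorphism classes of rings of order $p^n$. The main term is an explicit sum of size $p^{\frac{4}{27}n^3-\frac13n^2+O(n)}$. The relative error is $p^{-\frac49n^2+O(n)}$, and the constant $\frac49$ is best possible. We prove similar formulae for rings with identity and (with $\frac29$ in place of $\frac49$) for commutative rings with and without identity. These results improve the theorems of Blackburn and McLean, which determine the exponent to within $O(n^{5/2})$, and they sharpen estimates recently announced by Li and Qiao.
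\end{abstract}

\section{Introduction}

Let $f(N)$ denote the number of isomorphism classes of rings with $N$ elements. (Rings are associative, but need not have an identity.) How large is $f(N)$, and what does a typical finite ring look like?

Splitting a ring into its primary components shows that $f$ is multiplicative, so the heart of the problem is the case $N=p^n$ with $p$ prime. Kruse and Price~\cite{KP}, adapting the work of Higman~\cite{Higman} and Sims~\cite{Sims} on $p$-groups, stated that $\log_pf(p^n)=\frac4{27}n^3+O(n^{8/3})$. Poonen~\cite{Poonen} gave the corresponding statement, with $\frac2{27}$, for commutative rings. Both arguments used a faulty reduction to algebras. Blackburn and McLean~\cite{BM} found proofs that avoid it, and lowered the error terms to $O(n^{5/2})$. They also raised the possibility that almost all rings of order $p^n$ are nilpotent.

In 2026, Li and Qiao~\cite{LQ} and Su and Xia~\cite{SX} proved that almost all $p$-groups have class two. Li and Qiao~\cite[Section~1.3]{LQ} also announced the following results on rings, for fixed $p$, deferring the proofs to a later paper. The exponent $\log_pf(p^n)$ is $\frac4{27}n^3-\frac13n^2+O(n)$, and its commutative analogue is $\frac2{27}n^3-\frac29n^2+O(n)$. The conditions
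\begin{equation}\label{K}
R^3=0,\qquad pR\subseteq R^2,\qquad pR^2=0
\end{equation}
fail for a proportion at most $p^{-n^2/3+O(n^{5/3})}$ of rings, and at most $p^{-n^2/9+O(n^{5/3})}$ of commutative rings. For commutative rings with identity they announced an asymptotic formula with relative error $O(p^{-cn})$ for some $c>0$, and the truth of a conjecture of Poonen~\cite[Conjecture~11.4]{Poonen}.

Our aim is to determine $f(p^n)$ itself. Write $\gb{a}{t}$ for the number of $t$-dimensional subspaces of $\F_p^a$. We show (Theorem~\ref{main}) that
\[
f(p^n)=\Bigl(1+p^{-\frac49n^2+O(n)}\Bigr)\sum_{r+t=n}\frac{\gb{r^2+r}{t}+(p-2)\gb{r^2}{t}}{|\GL_r(p)|}.
\]
The implied constant does not depend on $p$, and it bounds the exponent on both sides, so the error really has this size. It follows (Theorem~\ref{closed}) that
\[
f(p^n)\sim c\,p^{\rho(\rho+3)(n-\rho)-n^2}\prod_{i\ge1}(1-p^{-i})^{-2},
\]
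where $\rho=\lfloor 2n/3\rfloor$, and $c=1+p^{-2}$ or $c=1$ according as $3$ does or does not divide $n$. The proportion of rings that are not nilpotent is $p^{-\frac49n^2+O(n)}$, as is the proportion for which \eqref{K} fails (Theorem~\ref{typical}). There are parallel theorems for rings with identity. The proof has three steps.
\begin{enumerate}
\item In Section~\ref{shallow} we count the rings with $R^3=pR^2=p^2R=0$, which we call shallow, as orbits of a linear group.
\item In Section~\ref{nilpotent} we measure the failure of a nilpotent ring to be shallow by an integer $k$, its defect. Associativity forces $k$ matrices of structure constants to have rank at most $k$, and this makes rings of positive defect rare. This is the main new step.
\item In Section~\ref{general} we show that nearly every ring has a Peirce corner of bounded index that is nilpotent or local.
\end{enumerate}

Commutative rings need one further lemma, which is proved in Section~\ref{commutative}. For them, with or without identity, the relative error is $p^{-\frac29n^2+O(n)}$. Thus we prove the estimates announced in~\cite{LQ}, for whose statements Li and Qiao have priority. We go beyond them by giving asymptotic formulae in all four cases, by finding the true size of the errors and of the exceptional proportions, and by making everything uniform in $p$.

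Finally, in the appendix, we use this uniformity to find the exact dimensions of the varieties of associative and of commutative complex algebras of large dimension.

\paragraph{Conventions} Rings are counted up to isomorphism, and $J(R)$ is the Jacobson radical of $R$. For a finite abelian $p$-group $G$ we put $\ell(G)=\log_p|G|$. Implied constants are absolute, and $n$ is assumed to exceed an absolute constant. (In a statement involving a constant $L$, this threshold may depend on $L$.) Unless we say otherwise, our statements hold in each of two settings. In the \emph{general setting}, $q(r)=r^2$ and $\gamma=\frac4{27}$. In the \emph{commutative setting}, all rings are commutative, all bilinear maps $V\times V\to W$ are symmetric, $q(r)=\frac12r(r+1)$ and $\gamma=\frac2{27}$. If $r+t=m$ and $a=r-2m/3$, then
\begin{equation}\label{cubic}
r^2t=\tfrac4{27}m^3-a^2(r+m/3).
\end{equation}
So $q(r)t\le\gamma m^3+m^2$ always, and
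\begin{equation}\label{far}
q(r)t\le(\gamma-10^{-3})m^3+m^2\quad\text{if } r\le 3m/5\text{ or }t\le m/5.
\end{equation}

\section{Finite shallow rings}\label{shallow}

For a nilpotent ring $J$ of $p$-power order, define
\[
\Phi=pJ+J^2,\quad \Psi=p\Phi+J\Phi+\Phi J,\quad V=J/\Phi,\quad W=\Phi/\Psi,
\]
and let $r=\dim V$ and $t=\ell(\Phi)$. Multiplication induces a bilinear map $\beta:V\times V\to W$. We say that $J$ is \emph{shallow} if $\Psi=0$.

Call a ring $R$ \emph{split local} if it has an identity and $R/J(R)\cong\F_p$. The element $\pi=p1$ then lies in $J=J(R)$, so $\Phi=J^2$ and $\Psi=J^3$. Writing $\Z\oplus J$ for $J$ with an identity adjoined, we have $R\cong(\Z\oplus J)/\Z(p-\pi)$, so $J$ and $\pi$ determine $R$. Conversely, this formula defines a split local ring whenever $\pi\in J$ satisfies $\pi x=x\pi=px$ for all $x\in J$. We call $R$ shallow if $J$ is.

We begin with two lemmas. The first is in the spirit of Higman's construction~\cite{Higman}. The second, and the use we make of it, parallel arguments for alternating maps in~\cite{BLQR} and~\cite[Section~3]{SX}.

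\begin{Lem}\label{data}
Fix $\F_p$-spaces $V$ and $W$ of dimensions $r$ and $t$. The shallow rings with these parameters correspond to the orbits of $\GL(V)\times\GL(W)$ on the following data, in which $\beta:V\times V\to W$ is bilinear.
\begin{enumerate}
\item[\textup{(i)}] For nilpotent rings: pairs $(\beta,\alpha)$, where $\alpha:V\to W$ is linear and the values of $\alpha$ and $\beta$ together span $W$.
\item[\textup{(ii)}] For split local rings: pairs $(\beta,\bar\pi)$, where the values of $\beta$ span $W$, and either $\bar\pi\in W$, or $\bar\pi\in V\setminus\{0\}$ and $\beta(\bar\pi,v)=\beta(v,\bar\pi)$ for all $v\in V$.
\end{enumerate}
\end{Lem}
\begin{proof}
In (i), let $\alpha$ be induced by multiplication by $p$, and lift a basis $v_1,\dots,v_r$ of $V$ to $x_1,\dots,x_r\in J$. The rules $px_i=\alpha(v_i)$, $x_ix_j=\beta(v_i,v_j)$ and $JW=WJ=0$ determine $J$. For any data they define a shallow ring of order $p^{r+t}$.

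In (ii), let $\bar\pi$ be $\pi$ if $\pi\in W$, and the image of $\pi$ in $V$ otherwise. In the first case $J$ is given by (i) with $\alpha=0$. In the second it is given by (i) with $\alpha=\beta(\bar\pi,\cdot)$, and we may take $x_1=\pi$. So the data determine $(J,\pi)$, and all data arise.
\end{proof}

\begin{Lem}\label{forms}
Suppose that $\dim V=r$ and $\dim W=t$, where $r+t\le m$ and $r,t\ge m/6$. Let $\sigma$ and $\tau$ be endomorphisms of $V$ and $W$. Let $\sigma'$ be $1$ or, if $\sigma$ is invertible, either $1$ or $\sigma$. Let $\mathcal B$ be the space of bilinear maps $\beta$ such that $\beta(\sigma x,\sigma'y)=\tau\beta(x,y)$ for all $x,y\in V$.
\begin{enumerate}
\item[\textup{(i)}] For every $L$ there is a $K$ with the following property. If $m$ is large and $\dim\mathcal B\ge q(r)t-Lm^2$, then $\sigma-\lambda$ and $\tau-\lambda\lambda'$ have rank at most $K$ for some $\lambda\in\F_p$. Here $\lambda'=1$ if $\sigma'=1$, and $\lambda'=\lambda$ otherwise.
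\item[\textup{(ii)}] If $\sigma'=\sigma$ and $(\sigma,\tau)$ is not a pair of scalars $(\lambda,\lambda^2)$, then
\[
\dim\mathcal B\le\max\{(q(r-1)+3)t,\ q(r)(t-1)\}.
\]
\end{enumerate}
\end{Lem}
\begin{proof}
Suppose that $v_1,\sigma v_1,\dots,v_d,\sigma v_d$ are independent, and complete them to a basis by $c_1,\dots,c_{r-2d}$. For $\beta\in\mathcal B$, the value $\beta(\sigma v_i,c_j)=\tau\beta(v_i,\sigma'^{-1}c_j)$ is determined by the row of $\beta$ indexed by $v_i$. So $\mathcal B$ has codimension at least $d(r-2d)t$ in the space of all bilinear maps. In the general setting with $\sigma'=\sigma$, the values $\beta(c_j,\sigma v_i)$ are likewise determined by the columns indexed by the $v_i$, and the bound doubles.

Now take $d$ as large as possible. Let $U$ be the span of the $v_i$ and $\sigma v_i$, and let $C$ be the span of the $c_j$. By maximality $\sigma c\in U+\langle c\rangle$ for all $c\in C$, so $(\sigma-\lambda)C\subseteq U$ for some scalar $\lambda$. Thus $\sigma$ acts as $\lambda$ on a subspace $V_0$ of codimension at most $4d$. Every $\beta\in\mathcal B$ maps $V_0\times V_0$ into the kernel of $\tau-\lambda\lambda'$. So $\mathcal B$ has codimension at least $q(\dim V_0)\operatorname{rank}(\tau-\lambda\lambda')$.

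In (i), the first bound, applied to $\lceil40L\rceil$ of the vectors $v_i$, shows that $d<\lceil 40L\rceil$. The second then bounds the rank of $\tau-\lambda\lambda'$. For (ii), apply the first bound to one vector if $d\ge1$, and use the second bound if $d=0$.
\end{proof}

Let $\delta=\gcd(2,p-1)$. With sums over positive integers $r$ and $t$, define
\begin{align*}
M(n)&=\sum_{r+t=n}\frac{\gb{q(r)+r}{t}+(p-2)\gb{q(r)}{t}}{|\GL_r(p)|},\\
M_1(n)&=\sum_{r+t=n-1}\frac{\bigl(p-1+\delta(p^t-1)\bigr)\gb{q(r)}{t}+(p^r-1)\gb{q(r-1)+r}{t}}{|\GL_r(p)|}.
\end{align*}
When counting nilpotent rings of order $p^n$, put $m=n$ and $\epsilon=1$. When counting split local rings of order $p^n$, put $m=n-1$ and $\epsilon=0$. Define
\[
H(r,t)=q(r)t+\epsilon rt-r^2-t^2,\qquad \mu(m)=\max_{r+t=m}H(r,t).
\]
By \eqref{cubic} there is a constant $\nu$ such that, for $r+t=m$ and $a=r-2m/3$,
\begin{equation}\label{peak}
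H(r,t)=\gamma m^3-\nu m^2-\tfrac{27}4\gamma a^2(r+m/3)+O(m(|a|+1)).
\end{equation}
Recall that $1\le\gb{b}{t}/p^{t(b-t)}\le4$ for $t\le b$, and that $\frac14\le|\GL_r(p)|/p^{r^2}\le1$. So each of $M(n)$ and $M_1(n)$ is $p^{\mu(m)+O(n)}$, for the appropriate $m$ and $\epsilon$. Evaluating at $a=O(1)$ gives
\begin{equation}\label{size}
M(n)=p^{\gamma n^3-cn^2+O(n)},\qquad M_1(n)=p^{\gamma n^3-c_1n^2+O(n)},
\end{equation}
where $(c,c_1)$ is $(\frac13,1)$ in the general setting and $(\frac29,\frac23)$ in the commutative setting. In particular, replacing $n$ by $n-1$ multiplies either function by $p^{-3\gamma n^2+O(n)}$, and $M_1(n)=M(n-1)p^{-\frac29n^2+O(n)}$.

\begin{Thm}\label{shallow count}
The number of shallow nilpotent rings of order $p^n$ lies between $M(n)$ and $M(n)+M(n-1)p^{O(n)}$. The same holds for shallow split local rings, with $M_1$ in place of $M$. In both cases, at most $p^{H(r,t)+O(n)}$ of these rings have given parameters $r,t\ge m/6$.
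\end{Thm}
\begin{proof}
For $r,t\ge1$, we count the orbits in Lemma~\ref{data} by averaging the number of fixed points of $(\sigma,\tau)\in\GL(V)\times\GL(W)$.

Consider first the pairs $(\lambda,\lambda^2)$, which fix every $\beta$. If $\lambda\neq1$, such a pair fixes $\alpha$ only when $\alpha=0$. It fixes a non-zero $\bar\pi\in W$ only when $\lambda^2=1$, and a non-zero $\bar\pi\in V$ only when $\lambda=1$. In the last case, the condition on $\beta$ says that it factors through a quotient of $V\otimes V$ of dimension $q(r-1)+r$. There are $|\GL_t(p)|\gb bt$ surjections $\F_p^b\to W$. So these pairs contribute exactly the $(r,t)$ term of $M(n)$ or $M_1(n)$, and the lower bounds follow.

By \eqref{far}, the parameters with $\min(r,t)<m/6$ account for at most $p^{(\gamma-10^{-3})m^3+O(m^2)}$ rings, so suppose that $r,t\ge m/6$. A pair $(\sigma,\tau)$ fixes at most $|\mathcal B|\,p^{\epsilon rt+O(m)}$ data, where $\mathcal B$ is as in Lemma~\ref{forms} with $\sigma'=\sigma$. The pairs with $\dim\mathcal B<q(r)t-2m^2$ have $\sum|\mathcal B|\le p^{q(r)t-m^2}\le p^{q(r)(t-1)}$. By Lemma~\ref{forms}(i), there are only $p^{O(m)}$ other pairs. By Lemma~\ref{forms}(ii), all the pairs not of the form $(\lambda,\lambda^2)$ therefore contribute at most
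\[
\bigl(p^{H(r-1,t)}+p^{H(r,t-1)}\bigr)p^{O(m)}
\]
to the average. This is at most $p^{\mu(m-1)+O(m)}$, and also at most $p^{H(r,t)+O(m)}$.
\end{proof}

\section{Finite nilpotent rings}\label{nilpotent}

For a nilpotent ring $J$ of $p$-power order, let
\[
Z=\{z\in\Phi: pz=0\text{ and }Jz=zJ=0\}.
\]
The \emph{defect} of $J$ is $k=\ell(\Phi/Z)$, so $J$ is shallow exactly when $k=0$. We first show that the defect is nearly always bounded (Theorem~\ref{bounded}). We then count the rings of bounded defect by splitting off a shallow quotient (Theorem~\ref{not shallow}).

A \emph{marked ring} is a nilpotent ring $J$ together with elements $x_1,\dots,x_r$ that map onto a basis of $V$. These elements generate $J$ as a ring. The \emph{table} of a marked ring is the matrix $(x_ix_j)$, which has entries in $\Phi$. We may choose subgroups $0=Y_0<Y_1<\dots<Y_t=\Phi$, each of index $p$ in the next, such that $JY_j+Y_jJ\subseteq Y_{j-1}$ and $Y_{t-k}=Z$. The additive group of $J$, with this chain and the elements $x_i$, is a \emph{frame}. Choose $y_j\in Y_j\setminus Y_{j-1}$. The frame is determined by expressing each $px_i$ and $py_j$ in terms of $y_1,\dots,y_t$, so there are at most $p^{(r+t)t}$ frames up to isomorphism. In the lemmas below we fix $r$, $t$, $k$ and a frame, and we count the \emph{admissible} multiplications: those that make the frame into a marked ring in the way just described.

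The first lemma is a one-sided form of the generation argument of Sims that is used in~\cite{KP} and~\cite{BM}.

\begin{Lem}\label{determine}
Let $S\subseteq\{x_1,\dots,x_r\}$ and write $SJ=\sum_{x\in S}xJ$. An admissible multiplication such that $J^2\subseteq SJ+pJ+Z+J^3$ is determined by its table and the maps $z\mapsto xz$ on $\Phi$, for $x\in S$. In particular, at most $2^rp^{k^2t}$ admissible multiplications have a given table.
\end{Lem}
\begin{proof}
Let $*$ be a second admissible multiplication with the same table and maps. We have $J=X+\Phi$, where $X$ is the additive span of the $x_i$. So $xa=x*a$ for all $x\in S$ and $a\in J$. The subgroup
\[
D=\{a\in J: ax_j=a*x_j\text{ for all }j\}
\]
contains $X+Z$, and by associativity it is closed under left multiplication by $S$. Since $SJ+pJ+Z$ is a right ideal and $J$ is nilpotent, our hypothesis gives $J^2\subseteq SJ+pJ+Z$. Hence $J=D+SJ+pJ$, and substituting this equation into itself repeatedly gives $J=D$. So each word in the $x_j$ has the same value, and acts in the same way on the right, under both multiplications. The words span $J$, and so the multiplications agree.

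Since $J^2=\sum_ix_iJ$, there is always a set $S$ with $|S|\le k$ and $J^2\subseteq SJ+Z$. Each $x\in S$ acts by one of at most $p^{kt}$ homomorphisms $\Phi/Z\to\Phi$. This proves the last statement.
\end{proof}

\begin{Lem}\label{tables}
If $k\le r$, the number of tables of admissible multiplications is at most $p$ to the power $q(r)t-kq(r-k)+k(t+2r)$.
\end{Lem}
\begin{proof}
Take an admissible multiplication. Consider the characters of $\Phi$ of the forms
\[
z\mapsto\chi(az),\qquad z\mapsto\chi(za),\qquad z\mapsto\chi(pz),
\]
where $a\in J$ and $\chi\in\operatorname{Hom}(\Phi,\mathbb Q/\Z)$. This set of characters is closed under multiplication by $p$, and its common kernel is $Z$. So it contains characters $\psi_1,\dots,\psi_k$ such that the groups $\Phi_h=\ker\psi_1\cap\dots\cap\ker\psi_h$ descend from $\Phi_0=\Phi$ to $\Phi_k=Z$ in steps of index $p$.

Let $A_h$ be the matrix $(\psi_h(x_ix_j))$. If $\psi_h(z)=\chi(az)$, then associativity shows that row $i$ of $A_h$ is the image of $ax_i+Z$ under the homomorphism
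\[
\Phi/Z\to(\mathbb Q/\Z)^r,\qquad z+Z\mapsto(\chi(zx_j))_{j}.
\]
So the rows generate a group of order at most $p^k$. The same holds for characters of the third form, with $px_i$ in place of $ax_i$. For characters of the second form it holds for the columns. The row group and column group of $A_h$ are dual to each other, so in every case both have order at most $p^k$.

Choose $k$ rows that generate the row group and $k$ columns that generate the column group, using the same indices in the commutative setting. The entries in these rows and columns determine $A_h$. Indeed, any row is an integer combination of the chosen rows, and a combination that agrees with it in the chosen columns agrees with it everywhere.

There are at most $(p^t4^r)^k$ choices for the characters, rows and columns; fix them. Suppose that the table is known modulo $\Phi_{h-1}$. Each entry has $p$ lifts modulo $\Phi_h$, and $\psi_h$ distinguishes them. So once we have lifted the $q(r)-q(r-k)$ independent entries in the chosen rows and columns of $A_h$, the other lifts are forced. After $k$ steps the table is known modulo $Z$, and $p^{q(r)(t-k)}$ choices remain.
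\end{proof}

The next lemma is a coarse estimate, which we need in order to exclude very large defects.

\begin{Lem}\label{coarse}
With at most $p^{\gamma n^3-n^{5/2}}$ exceptions, the nilpotent rings of order $p^n$ have $r\ge3n/5$ and arise from a set of admissible multiplications that has at most $p^{O(n^{5/2})}$ members with any given frame and table.
\end{Lem}
\begin{proof}
We treat the general setting here, and the commutative setting in Section~\ref{commutative}. Let $N=pJ+J^3$. The entries of the table span the vector space $\Phi/N$. Select rows of the table one at a time, for as long as there is a row whose entries raise the dimension of the span by more than $\sqrt n$. At most $\sqrt n$ rows are selected; let their entries span $N_0/N$. Then select further rows, each raising the dimension, until $\Phi/N$ is spanned. If $\Delta$ further rows are used, then $\Delta\le r$ and $\ell(N_0)\le t-\Delta$.

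There are at most $p^{n^2}$ choices for $N_0$. Modulo $N_0$, the entries of each row span a space of dimension at most $\sqrt n$, so each row has $p^{O(n^{3/2})}$ possibilities. Hence at most $p^{r^2(t-\Delta)+O(n^{5/2})}$ tables occur with a given $\Delta$. Lemma~\ref{determine} applies to the set $S$ of generators that index the selected rows. Each $x\in S$ maps $Y_j$ into $Y_{j-1}$, and so acts on $\Phi$ in one of at most $p^{t^2/2}$ ways. Thus each table extends in at most $p^{\Delta t^2/2+O(n^{5/2})}$ ways, and the number of rings with given parameters is at most $p^{E+O(n^{5/2})}$, where
\[
E=r^2t-\Delta(r^2-t^2/2).
\]
Suppose that $r<3n/5$. As $E$ is linear in $\Delta\in[0,r]$,
\[
E\le\max\{r^2t,\ \tfrac12r(n^2-3r^2)\}\le\tfrac{18}{125}n^3,
\]
and $\frac{18}{125}<\gamma$. If $r\ge3n/5$, then $E\le\gamma n^3-\Delta n^2/4$. So, for a suitable constant $C$, we may treat as exceptions all rings with $r<3n/5$ or $\Delta>C\sqrt n$.
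\end{proof}

\begin{Thm}\label{bounded}
There are at most $p^{\gamma n^3+O(n^2)}$ nilpotent rings of order $p^n$. For every $L$ there is a $K$ such that all but at most $p^{\gamma n^3-Ln^2}$ of them satisfy
\begin{equation}\label{good}
r\ge3n/5,\qquad t\ge n/5,\qquad k\le K.
\end{equation}
\end{Thm}
\begin{proof}
Discard the exceptions in Lemma~\ref{coarse}. Then $k\le t\le2n/5$, so $r-k\ge n/5$ and $q(r-k)\ge n^2/50$. By Lemmas~\ref{determine}, \ref{tables} and~\ref{coarse}, the number of rings with parameters $r,t,k$ is at most $p$ to the power
\[
q(r)t-kn^2/50+\min\{k^2t,\,Cn^{5/2}\}+O(n^2),
\]
for some constant $C$. The minimum is at most $kn^2/100$: use its first term if $k\le n/40$, and its second otherwise. So the exponent is at most $q(r)t-kn^2/100+O(n^2)$. Both statements now follow from \eqref{cubic} and \eqref{far}.
\end{proof}

We shall need the inequality
\begin{equation}\label{Psi}
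\ell(\Psi)\le2k^2+k.
\end{equation}
To see it, note that $\Phi$ is additively generated by $Z$ and at most $k$ elements of the form $pa$ or $ab$. We have $J(ab)\subseteq\Phi b$ and $(ab)J\subseteq a\Phi$, while $J(pa)+(pa)J\subseteq p\Phi$. Each of $\Phi b$, $a\Phi$ and $p\Phi$ is an image of $\Phi/Z$.

\begin{Thm}\label{not shallow}
At most $M(n-1)p^{O(n)}$ nilpotent rings of order $p^n$, and at most $M_1(n-1)p^{O(n)}$ split local rings of order $p^n$, are not shallow.
\end{Thm}
\begin{proof}
Let $R$ be such a ring, and let $J=J(R)$ have order $p^m$. There are at most $p^m$ choices for $R$ once $J$ is known. By \eqref{size} and Theorem~\ref{bounded} with $L=3$, we may therefore assume that $J$ satisfies \eqref{good}, with $m$ in place of $n$. Also $k\ge1$.

Choose a complement $Z_1$ to $Z\cap\Psi$ in $Z$, and a complement $Y/\Psi$ to the image of $Z_1$ in $W$. Then $Y$ and $Z_1$ are ideals of $R$, and $\Phi=Y\oplus Z_1$. By \eqref{Psi}, the integer $y=\ell(Y)=k+\ell(Z\cap\Psi)$ is bounded. Moreover, $J$ is isomorphic to the ring of pairs in $J/Y\times J/Z_1$ whose two components have the same image in $V$.

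The ring $R/Y$ is shallow, with parameters $r$ and $t-y$. By Theorem~\ref{shallow count} it has at most $p^{H(r,t-y)+O(n)}$ possible isomorphism types. For each type fix a representative, together with a basis of its space $V$. Lifting this basis makes $J/Z_1$ into a marked ring, and the representative and the marked ring together determine $J$.

Since $Z_1\cap\Psi=0$, the marked ring $J/Z_1$ has parameters $r$ and $y$ and defect $k$. As $y$ is bounded, it has $p^{O(n)}$ possible frames. So by Lemmas~\ref{determine} and~\ref{tables} there are at most $p^{q(r)(y-k)+O(n)}$ such marked rings. Finally,
\[
H(r,t-y)+q(r)(y-k)=H(r,t-k)+O(n)\le\mu(m-1)+O(n).
\]
Summing over $r$, $k$ and $y$ completes the proof.
\end{proof}

\section{Finite rings in general}\label{general}

We use the following theorem of Blackburn and McLean~\cite[Theorem~3.5]{BM}.

\begin{Thm}\label{extension}
Given a nilpotent ring $J$, at most $np^{7n^2+9n+2}$ rings of order $p^n$ have radical isomorphic to $J$.
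\end{Thm}

This bound is too large to be used directly in an asymptotic formula. It does, however, allow us to confine attention to rings with a very restricted Peirce decomposition.

\begin{Thm}\label{corner}
For all but at most $p^{\gamma n^3-2n^2}$ rings $R$ of order $p^n$, there is an idempotent $e\in\Z\oplus R$ such that $B=eRe$ has index $p^{O(1)}$ in $R$ and is nilpotent or split local. If $R$ has an identity, then $B$ is split local.
\end{Thm}
\begin{proof}
We discard several families of rings, each of size at most $p^{\gamma n^3-3n^2}$. Let $J=J(R)$ have order $p^m$. By Theorems~\ref{bounded} and~\ref{extension}, we may assume that $m=n-O(1)$ and that $J$ satisfies \eqref{good}, with $m$ in place of $n$ and with $K$ a fixed constant. Then $\ell(\Psi)=O(1)$, by \eqref{Psi}.

Once the map $\beta:V\times V\to W$ is known, there are $p^{O(n^2)}$ choices for $R$. Indeed, there are that many choices for a frame of $J$, for $\Psi$ and an identification of $\Phi/\Psi$ with $W$, and for a lift of $\beta$ to a table. Lemma~\ref{determine} and Theorem~\ref{extension} then apply.

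Left multiplication by $a\in R$ induces endomorphisms $\sigma$ of $V$ and $\tau$ of $W$ such that $\beta(\sigma x,y)=\tau\beta(x,y)$. There are at most $p^{n^2}$ pairs $(\sigma,\tau)$. So by Lemma~\ref{forms}(i), with $L$ a sufficiently large constant, we may assume that $R$ has the following property.
\begin{quote}
$(*)$ For each $a\in R$ there exists $\lambda\in\F_p$ such that left multiplication by $a-\lambda$ has rank $O(1)$ on both $V$ and $W$.
\end{quote}
By symmetry we may assume the same for right multiplication. If $a$ is idempotent then $\lambda$ must be $0$ or $1$, and so $\ell(aR)$ is $O(1)$ or $n-O(1)$. The same holds for $\ell(Ra)$.

Choose non-zero orthogonal idempotents $e_1,\dots,e_s\in R$ with $s$ as large as possible, and put $e_0=1-\sum_{i\ge1}e_i\in\Z\oplus R$. Then $s\le\ell(R/J)=O(1)$ and $R=\bigoplus_{i,j}e_iRe_j$. By maximality, $e_0Re_0$ has no non-zero idempotent and so is nilpotent, while $e_iRe_i$ is local for $i\ge1$. If $R$ has an identity, then $e_0R=0$.

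By the dichotomy above, there are $i$ and $j$ such that $e_iR$ and $Re_j$ have index $p^{O(1)}$. Hence so does $B=e_iRe_j$. If $i\ne j$ then $B^2=0$, so $R$ is determined by its additive group, the subgroup $B$ and $O(n)$ products. There are only $p^{O(n^2)}$ such rings, and we discard them. So $i=j$.

Finally, suppose that $i\ge1$, and that some $a\in B$ has residue outside the prime field. For every integer $\lambda$, the element $a-\lambda e_i$ is a unit of $B$, and so acts invertibly on $e_iV$. As $\dim e_iV=r-O(1)$, this contradicts $(*)$. So $B$ is split local.
\end{proof}

\begin{Thm}\label{main}
In both the general and the commutative setting, the number of rings of order $p^n$ is
\[
M(n)\bigl(1+p^{-3\gamma n^2+O(n)}\bigr),
\]
and the number of rings of order $p^n$ with identity is
\[
M_1(n)\bigl(1+p^{-3\gamma n^2+O(n)}\bigr).
\]
Each $O(n)$ term is bounded in absolute value by a multiple of $n$ that does not depend on $p$.
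\end{Thm}
\begin{proof}
By Theorems~\ref{shallow count} and~\ref{not shallow}, the number of nilpotent rings of order $p^n$ lies between $M(n)$ and $M(n)+M(n-1)p^{O(n)}$. The same holds for split local rings, with $M_1$ in place of $M$.

Let $R$, $e$ and $B$ be as in Theorem~\ref{corner}, and put $e'=1-e$. Then $R=B\oplus C$ additively, where $C=eRe'\oplus e'Re\oplus e'Re'$, and $b=\ell(C)$ is bounded. Given $B$, the ring $R$ is determined by the group $C$ and three bi-additive maps $B\times C\to C$, $C\times B\to C$ and $C\times C\to R$. There are $p^{O(n)}$ choices for these. So, for each $b$, there are at most
\begin{equation}\label{corners}
M(n-b)p^{O(n)}\qquad\text{and}\qquad M_1(n-b)p^{O(n)}
\end{equation}
such rings with $B$ nilpotent and with $B$ split local, respectively.

If $R$ is not nilpotent, then $b\ge1$ or $B$ is split local. So, by \eqref{size}, there are at most $M(n-1)p^{O(n)}$ non-nilpotent rings. If $R$ has an identity but is not split local, then $b\ge1$ and $B$ is split local. So there are at most $M_1(n-1)p^{O(n)}$ such rings. In both cases the exceptions in Theorem~\ref{corner} are absorbed by the bound.

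Conversely, the direct sums $\F_p\oplus B$ provide at least $M(n-1)$ non-nilpotent rings, and at least $M_1(n-1)$ rings with identity that are not local. The theorem now follows from \eqref{size}.
\end{proof}

The same argument describes the typical ring, and the typical non-nilpotent ring.

\begin{Thm}\label{typical}
Each of the following proportions is $p^{-3\gamma n^2+O(n)}$: among rings of order $p^n$, those that are not nilpotent, and those for which \eqref{K} fails; among rings of order $p^n$ with identity, those that are not split local with $J(R)^3=0$. All but a proportion at most $p^{-\frac29n^2+O(n)}$ of the non-nilpotent rings of order $p^n$ have the form $\F_p\oplus B$ with $B$ nilpotent.
\end{Thm}
\begin{proof}
For the first sentence, it only remains to count the shallow nilpotent rings with $pR\not\subseteq R^2$. For these we may write $W=W'\oplus\F_p$ with $R^2\subseteq W'$. By Lemma~\ref{data}, $R$ is determined by a shallow ring of order $p^{n-1}$ and a linear map $V\to\F_p$. So there are at most $M(n-1)p^{O(n)}$ of them.

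For the second sentence, \eqref{size} and \eqref{corners} show that we may assume that $B$ is nilpotent and $b=1$. Then $e\notin R$, so $e'$ is a non-zero idempotent of $R$ lying in $C$. Hence $C=e'Re'\cong\F_p$, and $R\cong\F_p\oplus B$.
\end{proof}

We now evaluate the main terms. Let $\eta=\prod_{i\ge1}(1-p^{-i})$, and let $[P]$ be $1$ or $0$ according as $P$ is true or false.

\begin{Thm}\label{closed}
In the general setting, up to a factor $1+O(p^{-n/4})$, the numbers of rings and of rings with identity of order $p^n$ are respectively
\begin{align*}
&\eta^{-2}\bigl(1+[3\mid n]\,p^{-2}\bigr)\,p^{\rho(\rho+3)(n-\rho)-n^2},&&\text{where }\rho=\lfloor2n/3\rfloor,\\
&\eta^{-2}\gcd(2,p-1)\,p^{\rho^2(n-\rho)-(n-1)^2},&&\text{where }\rho=\lfloor(2n+1)/3\rfloor.
\end{align*}
All but a proportion $O(p^{-n/4})$ of the rings with identity have characteristic $p^2$.
\end{Thm}
\begin{proof}
By \eqref{peak}, the terms of $M(n)$ or $M_1(n)$ for which $|r-2n/3|$ exceeds a suitable constant make up a proportion $O(p^{-n})$ of the sum. In the other terms we may replace $\gb bt$ by $\eta^{-1}p^{t(b-t)}$ and $|\GL_r(p)|$ by $\eta p^{r^2}$, with relative error $O(p^{-n/4})$.

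Put $a=\rho-2n/3$, so that $3a$ is an integer. To this accuracy, the term of $M(n)$ with $r=\rho$ is $\eta^{-2}p^{h(\rho)}$, where $h(\rho)=\rho(\rho+3)(n-\rho)-n^2$. For bounded $a$ we have $h(\rho+1)-h(\rho)=-2(a+1)n+O(1)$, and this difference is $2$ when $a=-1$. The first formula follows.

Similarly, the term of $M_1(n)$ with $r=\rho-1$ is $\delta\eta^{-2}p^{h(\rho)}$, where now $h(\rho)=\rho^2(n-\rho)-(n-1)^2$. The difference is $-(2a+1)n+O(1)$, and $|2a+1|\ge\frac13$. This gives the second formula. It comes entirely from the data with $\bar\pi\in W\setminus\{0\}$, and the rings given by these data have characteristic $p^2$.
\end{proof}

Uniformity in $p$ allows us to sum over all orders.

\begin{Thm}\label{cumulative}
Let $n=\lfloor\log_2N\rfloor$. In each of the four classes in Theorem~\ref{main}, the proportion of rings of order at most $N$ whose order is not $2^n$ is $2^{-3\gamma n^2+O(n)}$.
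\end{Thm}
\begin{proof}
The counting function $\phi$ of the class is multiplicative. By Theorem~\ref{main} and \eqref{size}, we have $\log_p\phi(p^a)=P(a)+O(a)$, where $P(a)=\gamma a^3-c'a^2$ and $c'>0$. (For bounded $a$, use $1\le\phi(p^a)\le p^{a^3+a}$.) Let $N'=2^aN''\le N$, with $N''$ odd and $N'\ne2^n$. Then $a\le n-1$. Since $\log_2N''<n+1-a$ and $(\log_23)^2>2$,
\[
\log_2\phi(N')\le P(a)+\tfrac12\gamma(n+1-a)^3+O(n).
\]
The first two terms form a convex function of $a\in[0,n-1]$. Checking the endpoints, we find that $\phi(N')\le\phi(2^{n-1})2^{O(n)}$. There are fewer than $2^{n+1}$ values of $N'$, and one of them is $2^{n-1}$, so the theorem follows.
\end{proof}

\section{Finite commutative rings}\label{commutative}

It remains to prove Lemma~\ref{coarse} in the commutative setting. By \eqref{far}, this follows from the lemma below. Its proof uses standard monomials, as in the theory of Gr\"obner bases, together with a familiar device for bounding the number of triangles in a graph.

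\begin{Lem}\label{monomials}
On a frame of order $p^n$, at most $p^{O(n^{5/2})}$ commutative admissible multiplications have a given table.
\end{Lem}
\begin{proof}
Order the monomials of positive degree in $x_1,\dots,x_r$ first by increasing degree and then lexicographically. Call a monomial \emph{standard} if its value in $J$ does not lie in the subgroup generated by $pJ$ and the values of larger monomials. The standard monomials give a basis of $J/pJ$, so there are at most $n$ of them. They have degree at most $n$ and include each $x_i$. Any multiple of a non-standard monomial is non-standard. A \emph{corner} is a non-standard monomial whose proper divisors of positive degree are all standard.

We claim that there are at most $n\sqrt{2n}$ corners of degree at least~$3$. Say that $i$ and $j$ (possibly equal) are neighbours if $x_ix_j$ is standard, and let $d_i$ be the number of neighbours of $i$. Then $\sum_i d_i\le2n$. If $j$ has $u$ neighbours $i$ with $d_i\ge d_j$, then $u^2\le ud_j\le2n$. Write a corner of degree at least $3$ as $x_iw$, where $d_i$ is maximal among its variables, and let $x_j$ be the first variable dividing $w$. Then $w$ is standard, and $i$ is a neighbour of $j$ with $d_i\ge d_j$. The claim follows.

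There are $p^{O(n^2)}$ choices for the set of standard monomials. The table gives the values of the corners of degree $2$. So there are $p^{O(n^{5/2})}$ choices for the values of all standard monomials and corners. We show that these values determine the multiplication.

Let $P$ be the ring of integer polynomials with zero constant term, and let $T$ be the span of the standard monomials. Let $\theta,\theta':P\to J$ be the evaluation maps for two multiplications that agree with our choices. The ideal $I=\ker\theta\cap\ker\theta'$ has $p$-power index and contains all monomials of degree greater than $n$. For each corner $c$ we may write $\theta(c)=\sum_w a_w\theta(w)$, where $w$ runs over the standard monomials and $p\mid a_w$ unless $w>c$. The same equation holds for $\theta'$, so $c-\sum a_ww\in I$. Every non-standard monomial is a multiple of a corner, and so is congruent modulo $I+pP$ to a combination of larger monomials. By downward induction $P=T+I+pP$, and hence $P=T+I$. Therefore $\theta=\theta'$. These maps are surjective homomorphisms, so the two multiplications coincide.
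\end{proof}

The theorems of Section~\ref{general} that were stated for both settings are now proved in the commutative setting too. Here is the analogue of Theorem~\ref{closed}. Its second formula agrees with the one announced in~\cite{LQ}.

\begin{Thm}\label{closed commutative}
Up to a factor $1+O(p^{-n/4})$, the numbers of commutative rings and of commutative rings with identity of order $p^n$ are respectively
\begin{align*}
&\eta^{-2}\bigl(1+[3\mid n-1]\,p^{-6}\bigr)\,p^{\frac12\rho(\rho+7)(n-\rho)-n^2},&&\rho=\lfloor(2n-2)/3\rfloor,\\
&\eta^{-2}\bigl(1+[3\mid n]\,p^{-4}\bigr)\,p^{\frac12(\rho-1)(\rho+4)(n-\rho)+\rho-1-(n-1)^2},&&\rho=\lfloor2n/3\rfloor.
\end{align*}
All but a proportion $O(p^{-n/4})$ of the commutative rings with identity are split local of characteristic $p^3$, with $J^3=0\ne J^2$ and $\dim J/J^2=2n/3+O(1)$.
\end{Thm}
\begin{proof}
We argue as for Theorem~\ref{closed}. The term of $M(n)$ with $r=\rho$, and the term of $M_1(n)$ with $r=\rho-1$, are each $\eta^{-2}p^{h(\rho)}(1+O(p^{-n/4}))$, where $h(\rho)$ is the displayed exponent. In the first case $h(\rho+1)-h(\rho)=-(a+\frac53)n+O(1)$, with value $6$ at $a=-\frac53$. In the second case the difference is $-(a+1)n+O(1)$, with value $4$ at $a=-1$. This proves the formulae.

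The data with $\bar\pi\in V$ and $\beta(\bar\pi,\bar\pi)\ne0$ give rings of characteristic $p^3$. They form at least
\[
(p^r-1)\Bigl(\gb{q(r)}t-\gb{q(r)-1}t\Bigr)\big/|\GL_r(p)|
\]
orbits. For $r=2n/3+O(1)$ this is $1-O(p^{-n/4})$ times the corresponding term of $M_1(n)$.
\end{proof}

Theorems~\ref{cumulative} and~\ref{closed commutative} together prove Poonen's conjecture~\cite[Conjecture~11.4]{Poonen}: almost all commutative rings with identity of order at most $N$ have order $2^{\lfloor\log_2N\rfloor}$ and the structure just described, with $p=2$.

\appendix
\setcounter{section}{1}
\setcounter{Thm}{0}
\section*{Appendix: Some varieties of algebras}

Let $X_n$ be the variety of associative algebra structures with identity on $\mathbb C^n$; in the commutative setting, take only the commutative structures. Neretin~\cite{Neretin} and Poonen~\cite{Poonen} showed that $\dim X_n=\gamma n^3+O(n^{8/3})$. Their lower bounds come from algebras whose radical has cube zero. We show that these algebras give the exact value.

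\begin{Thm}
For all sufficiently large $n$, the dimension of $X_n$ is
\[
d_n=n^2+\max_{r+t=n-1}\bigl(q(r)t-r^2-rt-t^2\bigr).
\]
\end{Thm}
\begin{proof}
The variety is defined by equations over $\Z$, and
\[
|X_n(\F_p)|=\sum_R|\GL_n(p)|/|\operatorname{Aut}R|,
\]
where $R$ runs over the $n$-dimensional $\F_p$-algebras with identity. If $R$ is shallow and split local, then $\operatorname{Aut}R$ is an extension of the stabiliser of $\beta$ by $\operatorname{Hom}(V,W)$. So these algebras contribute
\[
|\GL_n(p)|\sum_{r+t=n-1}\frac{\gb{q(r)}t}{p^{rt}|\GL_r(p)|},
\]
which lies between $p^{d_n}/4$ and $16np^{d_n}$. By \eqref{cubic} and \eqref{size}, we have $p^{d_n}=M_1(n)p^{n^2-\frac29n^2+O(n)}$.

By Theorem~\ref{typical}, there are at most $M_1(n)p^{-3\gamma n^2+O(n)}$ other algebras. In the general setting they contribute at most $p^{d_n-\frac29n^2+O(n)}$. In the commutative setting we apply Theorems~\ref{corner} and~\ref{bounded}. All but $p^{\gamma n^3-2n^2+O(n)}$ of the algebras have a split local direct factor $B$ of bounded codimension whose radical satisfies \eqref{good}. Each linear map $\varphi:V\to Z$ gives an automorphism of $B$, acting on the radical as $x\mapsto x+\varphi(x+\Phi)$. So $|\operatorname{Aut}R|\ge p^{r(t-k)}\ge p^{n^2/10}$, and the other algebras contribute at most $p^{d_n-n^2/10+O(n)}$.

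Thus, for fixed large $n$, we have $p^{d_n}/4\le|X_n(\F_p)|\le17np^{d_n}$ for every prime $p$. For a scheme $X$ of finite type over $\Z$, it is known that $\dim X(\mathbb C)\le d$ if and only if $|X(\F_p)|=O(p^d)$ as $p\to\infty$; see~\cite[Chapter~1]{Serre}. Hence $\dim X_n=d_n$.
\end{proof}

\end{document}
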